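\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{definition}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Leb}{\mathscr{L}^d}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sW}{\mathsf{W}}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\dist}{dist}

\title[The flow of weak Navier--Stokes solutions]{On the Lagrangian flow of weak solutions\\ of the Navier--Stokes equations}
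\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every distributional solution $u\in L^2([0,T]\times\T^d)$, $d\ge2$, of the incompressible Navier--Stokes equations has a unique measure-preserving flow. Neither an energy inequality nor a weak derivative of $u$ is assumed, and the density may be any bounded function. A similar statement holds for compressible fluids. The order of the dissipation is sharp: if $-\Delta$ is replaced by $(-\Delta)^\theta$ with $\theta<1$, or removed, there are unforced weak solutions with no regular Lagrangian flow.
\end{abstract}

\maketitle

\section{Introduction}

Let $\T^d:=(\R/\Z)^d$, $d\ge2$, with Lebesgue measure $\Leb$, and let $T>0$. This paper concerns the particle trajectories
\begin{equation}\label{eq:ODE}
X(t,x)=x+\int_0^t u(s,X(s,x))\,ds,\qquad x\in\T^d,\ t\in[0,T],
\end{equation}
of a fluid whose velocity $u$ solves the equations of motion only in the sense of distributions. We write $X_t:=X(t,\cdot)$.

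\begin{definition}
Let $u:[0,T]\times\T^d\to\R^d$ be Borel. A \emph{selection of characteristics} is a map $X:[0,T]\times\T^d\to\T^d$ such that every $X_t$ is Lebesgue measurable and, for almost every $x$, the function $t\mapsto u(t,X_t(x))$ is integrable and \eqref{eq:ODE} holds. It is a \emph{regular Lagrangian flow} if $(X_t)_\sharp\Leb\le C\Leb$ for some $C$ and all $t$. It is \emph{measure-preserving} if $(X_t)_\sharp\Leb=\Leb$ for all $t$.
\end{definition}

A divergence-free field has a unique regular Lagrangian flow if it lies in $L^1_tW^{1,1}_x$, by DiPerna and Lions \cite{DL89}, or in $L^1_tBV_x$, by Ambrosio \cite{Am04}. Bouchut and Crippa \cite{BC13} allow $\nabla u$ to be a singular integral of an $L^1$ function, and Bianchini and Bonicatto \cite{BB20} treat nearly incompressible $BV$ fields. See \cite{ABRV26} for a recent account.

Below one derivative, even existence can fail. For all $k\in\N$ and $\alpha<1$, Pappalettera \cite{Pa23} found a divergence-free field in $C^k_tC^\alpha_x$ with no measure-preserving selection, and left open whether absolutely continuous selections exist. Pitcho \cite{Pi24} showed that the bounded field of Depauw \cite{De03} has only a stochastic flow.

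These examples are not required to solve any equation. It is natural to ask whether the velocity of a fluid can behave in the same way. Consider
\begin{equation}\label{eq:NS}
\begin{cases}
\partial_t\rho+\dvg(\rho u)=0,\qquad \dvg u=0,\\
\partial_t(\rho u)+\dvg(\rho u\otimes u)+\nabla p+\nu(-\Delta)^\theta u=f+\dvg F,
\end{cases}
\end{equation}
with given $f,F\in L^1_{t,x}$. For $\nu>0$ and $\theta=1$ these are the Navier--Stokes equations, and for $\nu=0$ the Euler equations. A \emph{weak solution} is a pair $\rho\in L^\infty_{t,x}$, $u\in L^2_{t,x}$ that solves \eqref{eq:NS} in the sense of distributions on $(0,T)\times\T^d$, for some distribution $p$. When $\rho\equiv1$, this is just the integrability needed to define the nonlinear term.

Solutions of the Navier--Stokes equations in the energy class lie in $L^2_tH^1_x$, so \cite{DL89} applies to them. See \cite{Li96} for variable density, and \cite{RS09,Ga24} for uniqueness of trajectories. Since the work of Buckmaster and Vicol \cite{BV19} it is known that there are many other weak solutions, and questions about their trajectories were raised in \cite{GGKS23}. Some of them, such as those of \cite{CL22}, are weakly differentiable by construction. In general, however, a weak solution does not belong to $L^1_tBV_x$ (Proposition \ref{prop:notBV}). Our main result is that it always has a flow.

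\begin{thm}\label{thm:main}
Let $\nu>0$ and $\theta\ge1$, and let $(\rho,u)$ be any weak solution of \eqref{eq:NS}.
\begin{itemize}
\item[($i$)] The field $u$ has a measure-preserving selection of characteristics $X$. Every $X_t$ is injective outside a null set, and every regular Lagrangian flow of $u$ agrees with $X$ for almost every $x$.
\item[($ii$)] Every bounded solution of $\partial_t\vartheta+\dvg(u\vartheta)=0$, and in particular $\rho$, satisfies $\vartheta_t\circ X_t=\vartheta_0$ almost everywhere, for every $t$. Bounded solutions are therefore unique and renormalized.
\item[($iii$)] If $u^n\to u$ in $L^2_{t,x}$ and $X^n$ is a measure-preserving selection for $u^n$, then $\sup_t\dist(X^n_t,X_t)\to0$ in measure.
\end{itemize}
\end{thm}

Here and below, bounded solutions of a continuity equation are identified with their weakly-$*$ continuous representatives on $[0,T]$. The proof also covers the compressible system
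\begin{equation}\label{eq:CNS}
\begin{cases}
\partial_t\rho+\dvg(\rho u)=0,\\
\partial_t(\rho u)+\dvg(\rho u\otimes u)+\nabla p-\nu\Delta u-\nu'\nabla\dvg u=f+\dvg F,
\end{cases}
\end{equation}
with any pressure law and no assumption on $\dvg u$.

\begin{thm}\label{thm:compressible}
Let $\nu>0$ and $\nu+\nu'>0$. Suppose that $0\le\rho\in L^\infty_{t,x}$, $u\in L^2_{t,x}$ and $p,f,F\in L^1_{t,x}$ solve \eqref{eq:CNS} in the sense of distributions. Then there is a Borel map $X$ that solves \eqref{eq:ODE} for $\rho_0\Leb$-almost every $x$ and satisfies $(X_t)_\sharp(\rho_0\Leb)=\rho_t\Leb$ for every $t$. Every $X_t$ is injective outside a $\rho_0\Leb$-null set. Up to such a null set, $X$ is the only measurable solution of \eqref{eq:ODE} for which the measures $(X_t)_\sharp(\rho_0\Leb)$ have uniformly bounded densities.
\end{thm}

The condition $\theta\ge1$ in Theorem \ref{thm:main} cannot be relaxed, even for existence.

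\begin{thm}\label{thm:sharp}
Let $\nu\ge0$ and $0<\theta<1$. Consider \eqref{eq:NS} on $[0,1]\times\T^d$ with $\rho\equiv1$, $f=0$ and $F=0$.
\begin{itemize}
\item[($a$)] If $d\ge2$, there is a weak solution $u$, belonging to $L^1_tC^\alpha_x$ for every $\alpha<1$, such that $(X_t)_\sharp\Leb$ is singular for every selection of characteristics $X$ and every $t\in(0,1]$.
\item[($b$)] If $d\ge3$, there is a weak solution $u\in C_tL^2_x$ with no regular Lagrangian flow.
\end{itemize}
\end{thm}

In ($a$) we use the representative of $u$ that is continuous in space, so characteristics issue from every point. Theorems \ref{thm:main} and \ref{thm:sharp} show that $\theta=1$ is exactly the threshold above which every weak solution has a Lagrangian description. For the Euler equations, Burczak, Sz\'ekelyhidi and Wu \cite{BSW23} constructed H\"older solutions that dissipate passive scalars anomalously. That phenomenon is incompatible with ($ii$), but it does not by itself exclude a measure-preserving selection.

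Theorems \ref{thm:main} and \ref{thm:compressible} follow from a criterion for general vector fields. To state it, let $e_t(\gamma):=\gamma(t)$, and let $g_j$, $j\ge0$, be the spatial Littlewood--Paley blocks of a function $g$ (see Section \ref{sec:criterion}).

\begin{definition}
A \emph{regular plan} for $u$ is a finite positive Borel measure $\eta$ on $C([0,T],\T^d)$, concentrated on absolutely continuous integral curves of $u$, such that $(e_t)_\sharp\eta\le C_\eta\Leb$ for some constant $C_\eta$ and all $t$. It is \emph{deterministic at time $s$} if $\eta$-almost every $\gamma$ is a Borel function of $\gamma(s)$.
\end{definition}

\begin{thm}\label{thm:criterion}
Let $u\in L^2_{t,x}$. Suppose that, in the sense of distributions,
\begin{equation}\label{eq:class}
u=\partial_tA+b,\qquad A\in L^2_tH^2_x,\qquad b\in L^1_{t,x},\qquad \lim_{j\to\infty}2^j\|b_j\|_{L^1_{t,x}}=0.
\end{equation}
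Then every regular plan for $u$ is deterministic at every time.
\end{thm}

Fields in this class may have no spatial regularity at all. An example is $\sum_jj^{-1}\cos(4^jt)U(2^jx)$, where $U$ is a trigonometric polynomial with zero mean. Thus the derivative required in \cite{DL89} can be traded for oscillation in time. For a viscous fluid, \eqref{eq:class} is obtained by inverting the viscous operator in the momentum equation, as in the effective flux identities of Hoff and Lions \cite{Ho95,Li98}. Essentially, $A=\Delta^{-1}(\rho u)$ and $b=\Delta^{-1}\dvg(\rho u\otimes u)$.

We prove Theorem \ref{thm:criterion} by estimating the logarithm of the distance between two trajectories, following Crippa and De Lellis \cite{CDL08}. When $A=0$ the argument is close to that of \cite{BC13}. For constant density, parabolic smoothing would allow us to reduce to that case. No such smoothing estimate is available when $\rho$ is merely bounded, and the main point is to handle $\partial_tA$. This term is critical: its blocks have amplitude of order one at every frequency $2^j$, and they oscillate on the parabolic time scale $4^{-j}$. We remove them one after another by an ordered product of near-identity matrices. The remainder is a paraproduct, controlled precisely by $\|u\|_{L^2_{t,x}}^2+\|A\|_{L^2_tH^2_x}^2$.

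For Theorem \ref{thm:sharp} we build a cascade of shear flows that carries a circle-valued phase from infinitesimal to macroscopic scales. The force needed to sustain it is the divergence of an integrable stress when $\theta<1$. We remove this force by convex integration while preserving the cascade.

\section{A criterion without spatial derivatives}\label{sec:criterion}

Fix $\varphi\in C^\infty_c(\R^d)$ supported in $\{|k|\le2\}$ and equal to $1$ on $\{|k|\le1\}$. Let $P_{\le j}$ be the Fourier multiplier with symbol $\varphi(2^{-j}k)$, $k\in\Z^d$. Set $g_0:=P_{\le0}g$, $g_j:=(P_{\le j}-P_{\le j-1})g$ for $j\ge1$, and $g_{>j}:=g-P_{\le j}g$. We regard functions on $\T^d$ as periodic functions on $\R^d$. In this section matrices carry the operator norm.

\subsection{A Gronwall lemma with oscillations}
The following estimate is the core of the argument. We partition time according to the accumulated size of the coefficients, a device familiar from rough paths \cite{CLL13}.

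\begin{lem}\label{lem:gronwall}
Let $\mathcal J\subset\N$ have $n\ge1$ elements. Let $B_*\in L^1(0,T)$ and $B_j\in L^2(0,T)$, $j\in\mathcal J$, be matrix-valued, and let $M_j$ be absolutely continuous and matrix-valued. Put
\[
E_j:=B_j-\dot M_j,\qquad e:=|B_*|+\sum_{j\in\mathcal J}|E_j|,\qquad q_j:=4^{-j}|B_j|^2+4^j|M_j|^2,\qquad q:=\sum_{j\in\mathcal J}q_j.
\]
There is an absolute constant $C_0$ such that every solution of $\dot Z=(B_*+\sum_jB_j)Z$ satisfies
\[
|Z(t)|\le|Z(s)|\exp\Big(C_0+C_0\int_0^T(e+nq)\Big)\qquad\text{for all }s,t\in[0,T].
\]
\end{lem}

\begin{proof}
Divide $[0,T]$ into at most $1+100\int_0^T(e+nq)$ intervals $I$ with $\int_I(e+nq)\le1/100$. It suffices to prove $|Z(t)|\le C|Z(s)|$ for $s,t$ in one such interval, with $C$ absolute.

Call $j$ \emph{slow} if $4^j|I|\le1$, and \emph{fast} otherwise. By Cauchy--Schwarz,
\begin{equation}\label{eq:slow}
\sum_{j\text{ slow}}\int_I|B_j|\le\sum_{j\text{ slow}}2^j|I|^{1/2}\Big(\int_Iq_j\Big)^{1/2}\le\frac15.
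\end{equation}
For fast $j$ let $m_j:=\max_I|M_j|$. Since $|I|^{-1}\le4^j$ and $2|M_j||B_j|\le q_j$,
\[
m_j^2\le\frac1{|I|}\int_I|M_j|^2+2\int_I|M_j|\big(|B_j|+|E_j|\big)\le2\int_Iq_j+2m_j\int_I|E_j|.
\]
Hence $m_j\le(2\int_Iq_j)^{1/2}+2\int_I|E_j|$, and
\begin{equation}\label{eq:fast}
\sum_{j\text{ fast}}m_j\le\Big(2n\int_Iq\Big)^{1/2}+2\int_Ie\le\frac14.
\end{equation}

From now on $j$ and $k$ are fast unless stated otherwise. Let $G$ be the product of the matrices $\Id-M_j$, with $j$ increasing from left to right. Denote by $G_{<k}$, $G_{\ge k}$, $G_{>k}$ the partial products over the indicated indices. By \eqref{eq:fast}, on $I$ all these products are within distance $1/3$ of $\Id$, and
\[
|G_{\ge k}-\Id|+|G_{>k}-\Id|\le3\sum_{j\ge k}|M_j|.
\]
The vector $W:=GZ$ satisfies $\frac23|Z|\le|W|\le\frac43|Z|$ and
\[
\dot W=G\Big(B_*+\sum_{j\text{ slow}}B_j\Big)Z+\sum_kG_{<k}\big(G_{\ge k}B_k-\dot M_kG_{>k}\big)Z.
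\]
Because of the ordering, $B_k$ interacts only with those $M_j$ for which $j\ge k$:
\[
G_{\ge k}B_k-\dot M_kG_{>k}=(G_{\ge k}-\Id)B_k-B_k(G_{>k}-\Id)+E_kG_{>k}.
\]
Moreover,
\[
\sum_{k\le j}|B_k||M_j|\le\frac12\sum_{k\le j}2^{k-j}\big(4^{-k}|B_k|^2+4^j|M_j|^2\big)\le q.
\]
Therefore $|\dot W|\le C(e+q+\sum_{j\text{ slow}}|B_j|)|W|$. By \eqref{eq:slow} the bracket has integral at most $1$ on $I$. Gronwall's inequality, in either direction of time, concludes the proof.
\end{proof}

\subsection{Difference quotients}
We next write increments as matrices acting on $x-y$, in a way that can be differentiated along trajectories. For smooth $g:\T^d\to\R^d$ and $x,y\in\R^d$, let
\begin{align*}
D_j[g](x,y):={}&\varphi(2^j(x-y))\int_0^1\nabla g(y+r(x-y))\,dr\\
&+\big(1-\varphi(2^j(x-y))\big)\,(g(x)-g(y))\otimes\frac{x-y}{|x-y|^2}.
\end{align*}
This matrix is linear in $g$ and smooth in $(x,y)$, and
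\begin{equation}\label{eq:increment}
D_j[g](x,y)\,(x-y)=g(x)-g(y).
\end{equation}

\begin{lem}\label{lem:quotient}
Suppose that $g$ has spectrum in $\{|k|\le2^{j+1}\}$. Define
\[
g^*(x):=\max_{0\le i\le2}\ \sup_{|z-x|\le2^{1-j}}2^{-ij}|\nabla^ig(z)|.
\]
Then $\|g^*\|_{L^r(\T^d)}\le C\|g\|_{L^r(\T^d)}$ for $1\le r\le\infty$, and
\[
2^{-j}|D_j[g](x,y)|+4^{-j}|\nabla_{x,y}D_j[g](x,y)|\le C\big(g^*(x)+g^*(y)\big).
\]
The constant $C$ does not depend on $j$.
\end{lem}

\begin{proof}
We have $g=2^{jd}\Phi(2^j\cdot)*g$ for a fixed Schwartz function $\Phi$. Thus
\[
g^*(x)\le C\int_{\R^d}2^{jd}(1+2^j|x-z|)^{-d-1}|g(z)|\,dz,
\]
and Young's inequality gives the first claim. The first term of $D_j[g]$ is supported in $\{|x-y|\le2^{1-j}\}$, and the second in $\{|x-y|\ge2^{-j}\}$. The second claim follows by differentiating each of them.
\end{proof}

\subsection{Proof of Theorem \ref{thm:criterion}}
Let $\eta$ be a regular plan and $s\in[0,T]$. Disintegrate $\eta=\int\eta_z\,d\mu(z)$ with respect to $e_s$, where $\mu=(e_s)_\sharp\eta$. Set $\pi:=\int\eta_z\otimes\eta_z\,d\mu(z)$. Both marginals of $\pi$ equal $\eta$. For $\pi$-almost every pair of curves we take lifts $x_t,y_t$ to $\R^d$ with $x_s=y_s$. We must show that $x_t\equiv y_t$, since this forces $\eta_z$ to be a Dirac mass for $\mu$-almost every $z$.

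Write $\|\cdot\|_r$ for the norm of $L^r_{t,x}$, and $\langle h\rangle:=\int\!\int_0^Th\,dt\,d\pi$. By regularity of the plan,
\begin{equation}\label{eq:compression}
\langle|g(t,x_t)|^r\rangle+\langle|g(t,y_t)|^r\rangle\le2C_\eta\|g\|_r^r
\end{equation}
for every Borel $g$. Define
\[
\eps_j:=2^j\|b_j\|_1+4^j\|u\|_2\|A_j\|_2,\qquad\omega_j:=\|u_j\|_2^2+16^j\|A_j\|_2^2.
\]
The assumptions give $\eps_j\to0$ and $\sum_j\omega_j<\infty$. Since $\partial_tA_j=u_j-b_j$, we may take $A_j$ to be a trigonometric polynomial in $x$ with absolutely continuous coefficients. The chain rule along $x_t$ and $y_t$ then applies.

Fix integers $1\le j_0<J$ and put
\[
Z(t):=(x_t-y_t,\,2^{-J})\in\R^{d+1}.
\]
We regard $d\times d$ matrices as acting on the first $d$ coordinates, extended by zero. Constants $C$ may depend on $u,A,b,\eta,T$, but not on $j_0$ or $J$.

\emph{Low frequencies.} Let $B_*:=\sum_{j\le j_0}D_j[u_j](x_t,y_t)$. By Lemma \ref{lem:quotient} and \eqref{eq:compression}, $\langle|B_*|\rangle\le C2^{j_0}$.

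\emph{Intermediate frequencies.} For $j_0<j\le J$ let
\[
B_j:=D_j[u_j](x_t,y_t),\qquad M_j:=D_j[A_j](x_t,y_t).
\]
Then
\[
E_j=B_j-\dot M_j=D_j[b_j]-\big(u(t,x_t)\cdot\nabla_x+u(t,y_t)\cdot\nabla_y\big)D_j[A_j],
\]
evaluated at $(x_t,y_t)$. Lemma \ref{lem:quotient}, \eqref{eq:compression} and Cauchy--Schwarz give
\[
\langle|E_j|\rangle\le C\eps_j,\qquad\langle q_j\rangle\le C\omega_j.
\]

\emph{High frequencies.} Choose $K>J$ with $2^J\|u_{>K}\|_1\le1$. Let $\tilde A:=\sum_{J<j\le K}A_j$ and $\tilde b:=\sum_{J<j\le K}b_j$. For a vector field $g$, define the matrix $N[g]$ on $\R^d\times\R$ by
\[
N[g](z,\zeta):=\big(2^J\zeta\,(g(t,x_t)-g(t,y_t)),\,0\big).
\]
Set $B_{J+1}:=N[u_{>J}]$ and $M_{J+1}:=N[\tilde A]$. The chain rule gives $E_{J+1}=N[u_{>K}+\tilde b-u\cdot\nabla\tilde A]$. By \eqref{eq:compression}, Bernstein's inequality and the almost orthogonality of the blocks,
\begin{align*}
\langle|E_{J+1}|\rangle&\le C\Big(1+\sum_{j>J}2^{J-j}\eps_j\Big)\le C,\\
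\langle q_{J+1}\rangle&\le C\big(\|u_{>J}\|_2^2+16^J\|\tilde A\|_2^2\big)\le C\sum_{j>J}\omega_j.
\end{align*}

\emph{Conclusion.} By \eqref{eq:increment}, $\dot Z=(B_*+\sum_{j=j_0+1}^{J+1}B_j)Z$, and $|Z(s)|=2^{-J}$. We apply Lemma \ref{lem:gronwall}, with $n\le J$, to $\pi$-almost every pair and integrate:
\[
\int\log\Big(2^J\max_t|Z(t)|\Big)\,d\pi\le C\Big(2^{j_0}+\sum_{j\le J}\eps_j+J\sum_{j>j_0}\omega_j\Big).
\]
The integrand is nonnegative. For $\delta>0$, the left-hand side is therefore at least
\[
\log(2^J\delta)\ \pi\big(\max_t|x_t-y_t|>\delta\big).
\]
Divide by $J$ and let $J\to\infty$. Since $\eps_j\to0$, we obtain
\[
\pi\big(\max_t|x_t-y_t|>\delta\big)\le C\sum_{j>j_0}\omega_j.
\]
Letting $j_0\to\infty$ and then $\delta\to0$ finishes the proof. \qed

\section{The viscous case}

We use the superposition principle in the following form; see \cite[Theorem 8.2.1]{AGS08}, applied after embedding the torus in Euclidean space. \emph{If $u\in L^2_{t,x}$ and $0\le\vartheta\in L^\infty_{t,x}$ solves $\partial_t\vartheta+\dvg(u\vartheta)=0$, then there is a regular plan $\eta$ for $u$ with $(e_t)_\sharp\eta=\vartheta_t\Leb$ for all $t$.} We denote the Leray projector by $\PP$.

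\subsection{The structure of the velocity}

\begin{lem}\label{lem:structure}
Under the assumptions of Theorem \ref{thm:main} or of Theorem \ref{thm:compressible}, the field $u$ satisfies \eqref{eq:class}.
\end{lem}

\begin{proof}
Up to its spatial mean, $f$ is the divergence of $\nabla\Delta^{-1}f\in L^1_{t,x}$, so we absorb it into $F$. Let $\bar u(t)$ be the spatial mean of $u$. The nonzero Fourier modes of the momentum equation give
\[
u-\bar u=\mathcal M\big(\partial_t(\rho u)+\dvg R\big),
\]
where $\mathcal M$ is a multiplier that annihilates constants. For \eqref{eq:NS},
\[
\mathcal M=-\nu^{-1}(-\Delta)^{-\theta}\PP,\qquad R=\rho u\otimes u-F.
\]
For \eqref{eq:CNS},
\[
\mathcal M=(\nu\Delta+\nu'\nabla\dvg)^{-1},\qquad R=\rho u\otimes u+p\,\Id-F.
\]
In both cases $R\in L^1_{t,x}$, and the symbol of $\mathcal M$ is smooth away from the origin and homogeneous of degree at most $-2$.

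Set $A:=\mathcal M(\rho u)$ and $b:=\bar u+\mathcal M\dvg R$. Then $A\in L^2_tH^2_x$, because $\rho u\in L^2_{t,x}$. Bernstein's inequality gives $2^j\|b_j\|_{L^1_{t,x}}\le C\|R_j\|_{L^1_{t,x}}$ for $j\ge1$, and in particular $b\in L^1_{t,x}$. Finally, $\|R_j\|_{L^1_{t,x}}\to0$. Indeed, the block operators are uniformly bounded on $L^1_{t,x}$, and they tend to zero on smooth functions.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:compressible}}
By Lemma \ref{lem:structure} and Theorem \ref{thm:criterion}, every regular plan for $u$ is deterministic at every time.

In the setting of Theorem \ref{thm:compressible}, let $\eta$ be a plan with marginals $\rho_t\Leb$. Determinism at time $0$ says that $\eta$ is the image of $\rho_0\Leb$ under a Borel map $x\mapsto X(\cdot,x)$. This map solves \eqref{eq:ODE} and transports $\rho$. Determinism at time $t$ says that $x$ is almost everywhere a function of $X_t(x)$, which is the asserted injectivity.

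If $\eta'$ is another regular plan, then $\eta+\eta'$ is regular too, and hence deterministic at time $0$. Consequently,
\begin{equation}\label{eq:concentration}
(e_0)_\sharp\eta'\ll(e_0)_\sharp\eta\quad\Longrightarrow\quad\gamma=X(\cdot,\gamma(0))\ \text{ for $\eta'$-almost every }\gamma.
\end{equation}
This gives uniqueness and proves Theorem \ref{thm:compressible}.

In the setting of Theorem \ref{thm:main}, the constant $1$ solves the continuity equation. The same argument, applied to a plan $\eta$ with marginals $\Leb$, proves ($i$). Now \eqref{eq:concentration} applies to every regular plan $\eta'$.

For ($ii$), we add a constant and assume $\vartheta\ge0$. The superposition principle and \eqref{eq:concentration} give $\vartheta_t\Leb=(X_t)_\sharp(\vartheta_0\Leb)$. Since $X_t$ preserves $\Leb$ and has an almost everywhere left inverse, $\vartheta_t\circ X_t=\vartheta_0$.

For ($iii$), let $\eta^n$ be the image of $\Leb$ under $x\mapsto X^n(\cdot,x)$. These measures are tight, because $\int\!\int_0^T|\dot\gamma|^2\,dt\,d\eta^n=\|u^n\|^2_{L^2_{t,x}}$. Let $\eta'$ be a limit point; its marginals are $\Leb$. For a vector field $c$, put
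\[
\Theta_c(\gamma):=\min\Big\{1,\ \sup_t\Big|\gamma(t)-\gamma(0)-\int_0^tc(r,\gamma(r))\,dr\Big|\Big\},
\]
where $\gamma$ is lifted to $\R^d$. If $c$ is continuous then so is $\Theta_c$, and $\int\Theta_c\,d\eta^n\le\|u^n-c\|_{L^1_{t,x}}$. Passing to the limit, we find $\int\Theta_u\,d\eta'\le2\|u-c\|_{L^1_{t,x}}$ for every continuous $c$. Thus $\eta'$ is a regular plan for $u$, and $\eta'=\eta$ by \eqref{eq:concentration}.

It follows that the graph measures $(\mathrm{id},X^n)_\sharp\Leb$ converge narrowly to $(\mathrm{id},X)_\sharp\Leb$. This is equivalent to convergence of the maps in measure; see \cite[Lemma 5.4.1]{AGS08}. \qed

\begin{rmk}
Part ($iii$) applies to the mollifications of $u$, in contrast with \cite[Corollary 1.3]{Pa23}. Part ($ii$) excludes anomalous dissipation of passive scalars. Indeed, let $\vartheta^\kappa$ be uniformly bounded solutions of $\partial_t\vartheta^\kappa+\dvg(u\vartheta^\kappa)=\kappa\Delta\vartheta^\kappa$ with datum $\vartheta_0$, satisfying the energy inequality. By ($ii$), $\vartheta^\kappa_T$ converges weakly to $\vartheta_0\circ X_T^{-1}$ as $\kappa\to0$. Hence
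\[
\limsup_{\kappa\to0}2\kappa\int_0^T\|\nabla\vartheta^\kappa\|_{L^2}^2\,dt\le\|\vartheta_0\|_{L^2}^2-\|\vartheta_0\circ X_T^{-1}\|_{L^2}^2=0.
\]
\end{rmk}

\section{The hypodissipative case}

In this section $\rho\equiv1$, $f=0$, $F=0$ and $\Lambda:=\nu(-\Delta)^\theta$. Put $s:=\max\{2\theta-1,0\}$.

\subsection{The velocity field}
Cascades of alternating shears appear in many constructions, for instance \cite{CCS23,EL24}. Ours is arranged to transport a linear phase.

For $n\ge1$ let $t_n:=1/n$ and $I_n:=(t_{n+1},t_n)$. Let $i(n)=1$ for odd $n$ and $i(n)=2$ for even $n$. Define
\[
c_n:\T^d\to\T,\qquad c_n(x):=2^nx_{i(n)}\bmod1.
\]
Choose smooth odd functions $S_n:\T\to\R$ with $\|S_n\|_{C^k}\le C_kn^{2k}$, such that $S_n(r)\equiv r\bmod1$ outside a set of measure $n^{-2}$. These are smoothed sawtooth functions. Choose also smooth $\zeta_n,\tilde\zeta_n\ge0$ with integral $1$ and $C^k$ norms at most $C_kn^{2k+2}$, compactly supported in the first and the second half of $I_n$ respectively.

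Writing $y=x_{i(n)}$ and $z=x_{i(n+1)}$, we set
\[
v_n(t,x):=-2^{-n-1}\zeta_n(t)S_n(2^ny)\,\partial_z+2^{-n}\tilde\zeta_n(t)S_n(2^{n+1}z)\,\partial_y,\qquad v:=\sum_nv_n,
\]
where $\partial_y,\partial_z$ denote the coordinate unit vectors. At each time $v_n$ is a shear with zero mean, so $\dvg v_n=0$ and $\dvg(v_n\otimes v_n)=0$. For $k\in\N$ and $\alpha\in[0,1)$,
\begin{equation}\label{eq:vn}
\|v_n\|_{C^k_tC^\alpha_x}\le C_kn^{2k+4}2^{-(1-\alpha)n}.
\end{equation}
In particular $v\in C^k_tC^\alpha_x$ for all such $k$ and $\alpha$.

The flow $\Phi_n$ of $v_n$ across $I_n$ first replaces $z$ by $z'=z-2^{-n-1}S_n(2^ny)$, and then replaces $y$ by $y'=y+2^{-n}S_n(2^{n+1}z')$. Both shears preserve $\Leb$. So, outside a set of measure $2n^{-2}$, we have $2^ny'\equiv2^ny+2^{n+1}z'\equiv2^{n+1}z\bmod1$. That is,
\begin{equation}\label{eq:phase}
\Leb\big(\{c_n\circ\Phi_n\ne c_{n+1}\}\big)\le2n^{-2}.
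\end{equation}
Let $L_n:=\int_{I_n}\|\nabla v_n\|_{L^\infty}\,dt$ and $\delta_n:=n^{-2}2^{-n}e^{-L_n}$.

\begin{lem}\label{lem:noflow}
Let $u=v+w$ with $\|w\|_{L^1(I_n\times\T^d)}\le\delta_n$ for all $n$, and let $\tau\in(0,1]$. A regular plan for $u$ on $[0,\tau]$ that is deterministic at time $0$ is the zero measure.
\end{lem}

\begin{proof}
Let $\eta$ be a regular plan and let $t_n\le\tau$. By Gronwall's inequality, every integral curve satisfies
\[
\dist\big(\gamma(t_n),\Phi_n(\gamma(t_{n+1}))\big)\le e^{L_n}\int_{I_n}|w(t,\gamma(t))|\,dt.
\]
Since $c_n$ is $2^n$-Lipschitz, this and \eqref{eq:phase} give
\[
\int\dist\big(c_n(\gamma(t_n)),c_{n+1}(\gamma(t_{n+1}))\big)\,d\eta\le3C_\eta n^{-2}.
\]
Hence $c_n(\gamma(t_n))$ converges $\eta$-almost everywhere to a Borel function $c(\gamma)\in\T$. For continuous $\psi\ge0$ on $\T^d\times\T$,
\begin{align*}
\int\psi(\gamma(0),c(\gamma))\,d\eta&=\lim_n\int\psi\big(\gamma(t_n),c_n(\gamma(t_n))\big)\,d\eta\\
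&\le C_\eta\lim_n\int_{\T^d}\psi(x,c_n(x))\,dx=C_\eta\int_{\T^d}\int_\T\psi(x,r)\,dr\,dx.
\end{align*}
The law of $(\gamma(0),c(\gamma))$ is therefore absolutely continuous on $\T^d\times\T$. If $\eta$ is deterministic at time $0$, this law is concentrated on a Borel graph, which is a null set. Thus $\eta=0$.
\end{proof}

\subsection{Removing the force}
The scheme below uses known building blocks: Mikado flows \cite{DS17}, their concentration in space \cite{MS18,Lu19}, and the temporal intermittency of Cheskidov and Luo \cite{CL22}. We give the proof because we need a version that is localized in time and has an $L^2$ bound.

Let $I\subset(0,1)$ be an open interval. A \emph{pair in $I$} consists of a smooth vector field $u$ and a smooth symmetric matrix field $R$, both compactly supported in $I\times\T^d$, such that
\[
\partial_tu+\dvg(u\otimes u+R)+\nabla p+\Lambda u=0,\qquad\dvg u=0
\]
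for some $p$. We treat two regimes at once, each with three norms:
\[
\begin{array}{lllll}
(a) & d\ge2,\ \theta\le1: & \sE=L^2_{t,x}, & \sS=L^1_{t,x}, & \sW=L^1_tW^{1,q}_x,\\[2pt]
(b) & d\ge3,\ \theta<1: & \sE=C_tL^2_x, & \sS=C_tL^1_x, & \sW=C_tL^1_x.
\end{array}
\]
In ($a$), the exponent $q\in(1,\infty)$ is arbitrary.

For a vector field $g$ with zero mean, let
\[
\RR g:=\nabla\Delta^{-1}g+(\nabla\Delta^{-1}g)^T-(\dvg\Delta^{-1}g)\,\Id.
\]
This matrix is symmetric and $\dvg\RR g=g$. The operator $\RR$ is bounded on $L^1$. For $1<r<\infty$, the operator $\RR\dvg$ is bounded on $L^r$, and $\RR\Lambda$ is bounded from the Bessel potential space $H^{s,r}$ to $L^r$.

\begin{lem}\label{lem:step}
Let $(u,R+a^2\xi\otimes\xi)$ be a pair in $I$, with $a\in C_c^\infty(I\times\T^d)$ and $\xi\in\Z^d\setminus\{0\}$. In either regime, for every $\eps>0$ there is a pair $(u+w,R+R')$ in $I$ such that
\[
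\|w\|_\sE\le|\xi|\,\|a\|_\sE+\eps,\qquad\|w\|_\sW+\|R'\|_\sS\le\eps.
\]
\end{lem}

\begin{proof}
We use two large parameters, $\sigma\in\N$ and $\mu$. Put $\ell:=(d-1)/2$.

\emph{Building blocks.} Let $x^\perp$ be the orthogonal projection of $x$ onto $\xi^\perp$, and fix $0\ne\Psi_0\in C_c^\infty(\xi^\perp)$. Let $\Psi$ be the periodization of $\mu^{\ell-2}\Psi_0(\mu x^\perp)$ over the lattice $\{k^\perp:k\in\Z^d\}$, and let $\phi:=\Delta\Psi$. For large $\mu$ the translates have disjoint supports. After multiplying $\Psi_0$ by a constant,
\[
\xi\cdot\nabla\Psi=0,\qquad\int_{\T^d}\phi^2=1,\qquad\|\nabla^k\Psi\|_{L^r}\le C_k\mu^{k-2+\ell-2\ell/r}.
\]
The antisymmetric matrix $\Omega:=\xi\otimes\nabla\Psi-\nabla\Psi\otimes\xi$ satisfies $\dvg\Omega=\phi\xi$. Set
\[
H:=\nabla\Delta^{-1}(\phi^2-1),\qquad Q:=\xi\otimes H+H\otimes\xi.
\]
Then $\dvg Q=(\phi^2-1)\xi$, and $H$ and $Q$ are bounded in $L^1$ uniformly in $\mu$.

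In regime ($b$) let $g\equiv1$. In regime ($a$) fix $G\in C_c^\infty(0,1)$ with $\int G^2=1$, and set $\kappa:=\mu^{1+\ell-\ell/q}$. Let $g(t)$ be the $\sigma^{-1}$-periodic function equal to $\kappa G(\kappa^2\sigma t)$ on $[0,\sigma^{-1}]$, so that
\begin{equation}\label{eq:g}
\|g\|_{L^1(0,1)}\le C\kappa^{-1},\qquad\|g'\|_{L^1(0,1)}\le C\sigma\kappa.
\end{equation}
In both regimes $\int_0^1g^2=1$, and $h(t):=\int_0^t(g^2-1)$ satisfies $|h|\le\sigma^{-1}$.

\emph{The new pair.} Let $w:=\tilde w+w_h$, where
\begin{gather*}
\tilde w:=\sigma^{-1}g\dvg\big(a\,\Omega(\sigma x)\big)=w_p+w_c,\qquad w_h:=-h\,\PP\dvg(a^2\xi\otimes\xi),\\
w_p:=g\,a\,\phi(\sigma x)\,\xi,\qquad w_c:=\sigma^{-1}g\,\Omega(\sigma x)\nabla a.
\end{gather*}
The fields $\tilde w$ and $w_h$ are divergence-free and have zero mean. With $a':=\xi\cdot\nabla(a^2)$, define
\[
R_{\rm osc}:=\sigma^{-1}\Big(a'Q(\sigma x)-\RR\big(Q(\sigma x)\nabla a'\big)\Big).
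\]
Here $Q(\sigma x)\nabla a'$ has zero mean, being the difference of the divergences of $a'Q(\sigma x)$ and of $\sigma a^2(\phi^2(\sigma x)-1)\xi\otimes\xi$. We obtain
\[
\dvg(w_p\otimes w_p)=g^2\dvg(a^2\xi\otimes\xi)+g^2\dvg R_{\rm osc}.
\]
Also, up to a gradient,
\[
\partial_tw_h+(g^2-1)\dvg(a^2\xi\otimes\xi)=-h\dvg\big(\partial_t(a^2)\,\xi\otimes\xi\big).
\]
Hence $(u+w,R+R')$ is a pair in $I$ if we define $R'$ by
\begin{align*}
-R':={}&\RR\partial_t\tilde w+\RR\Lambda w+u\otimes w+w\otimes u+(w\otimes w-w_p\otimes w_p)\\
&+g^2R_{\rm osc}-h\,\partial_t(a^2)\,\xi\otimes\xi.
\end{align*}

\emph{Estimates uniform in $\mu$.} The field $w_h$ is $O(\sigma^{-1})$ in $C_tC^2_x$. The last two terms of $R'$ are $O(\sigma^{-1})$ in $\sS$. Integrating by parts with $\phi^2-1=\dvg H$ gives
\[
\|w_p(t)\|_{L^2}^2=g^2|\xi|^2\big(\|a(t)\|_{L^2}^2+O(\sigma^{-1})\big).
\]
In regime ($a$) we also integrate by parts in time, using $g^2=1+h'$. In both regimes we find $\|w_p\|_\sE^2=|\xi|^2\|a\|_\sE^2+O(\sigma^{-1})$.

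\emph{Estimates as $\mu\to\infty$.} For fixed $\sigma$, for $1<r<\infty$ and for $0\le\beta\le1$,
\begin{gather*}
\|\tilde w(t)\|_{H^{\beta,r}}\lesssim|g|\,\mu^{\beta+\ell-2\ell/r},\qquad\|w_c(t)\|_{L^2}\lesssim|g|\,\mu^{-1},\\
\|\RR\partial_t\tilde w(t)\|_{L^r}\lesssim(|g|+|g'|)\,\mu^{-1+\ell-2\ell/r}.
\end{gather*}
We claim that
\begin{equation}\label{eq:vanish}
\|\tilde w\|_\sW+\|w_c\|_\sE+\|\RR\Lambda\tilde w\|_\sS+\|\RR\partial_t\tilde w\|_\sS\longrightarrow0\qquad\text{as }\mu\to\infty.
\end{equation}
In regime ($b$) we have $s<1\le\ell$. Thus $s+\ell-2\ell/r<0$ for $r$ close to $1$, and \eqref{eq:vanish} follows. In regime ($a$), \eqref{eq:g} gives
\[
\|\RR\Lambda\tilde w\|_\sS\lesssim\|\tilde w\|_\sW\lesssim\mu^{-\ell/q},\qquad\|\RR\partial_t\tilde w\|_\sS\lesssim\mu^{2\ell(1-1/r)-\ell/q},
\]
and we again take $r$ close to $1$.

Finally, $\|u\otimes w\|_\sS\le C\|w\|_\sW$ and
\[
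\|w\otimes w-w_p\otimes w_p\|_\sS\le\|w_c+w_h\|_\sE\big(2\|w_p\|_\sE+\|w_c+w_h\|_\sE\big).
\]
The lemma follows by choosing first $\sigma$ and then $\mu$ large.
\end{proof}

\begin{prop}\label{prop:realize}
Let $(V,R)$ be a pair in $I$ and let $\delta>0$. In either regime there is $w\in\sE$, vanishing for $t\notin I$, such that $V+w$ is a weak solution of \eqref{eq:NS} on $\R\times\T^d$ and
\[
\|w\|_\sE\le C_d\|R\|_\sS^{1/2}+\delta,\qquad\|w\|_\sW\le\delta.
\]
In regime ($a$) we may also require $w\in L^1_tW^{1,q'}_x$ for every $q'<\infty$.
\end{prop}

\begin{proof}
Take $\chi\in C_c^\infty(I,[0,1])$ equal to $1$ on the time support of $R$. For $\eps>0$ let $r:=2\chi^2(|R|^2+\eps^2)^{1/2}$, where $|R|$ is the Frobenius norm. With $\mathbf e_i$ the standard basis,
\[
R+(2d-1)r\,\Id=\sum_i(r+R_{ii})\,\mathbf e_i\otimes\mathbf e_i+\sum_{i<j}\sum_\pm\Big(r\pm\frac{R_{ij}}2\Big)(\mathbf e_i\pm\mathbf e_j)\otimes(\mathbf e_i\pm\mathbf e_j).
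\]
Since $R=\chi^2R$, each coefficient is $\chi^2$ times a positive smooth function. It is thus the square of some $a\in C_c^\infty(I\times\T^d)$, and $\|a\|_\sE^2\le4\|R\|_\sS+4\eps$.

We absorb the multiple of the identity into the pressure and apply Lemma \ref{lem:step} to the $d^2$ terms in turn. For any $\eps_1>0$, taking $\eps$ small enough, this produces a pair $(V+w^1,R^1)$ in $I$ with
\[
\|w^1\|_\sE\le C_d\|R\|_\sS^{1/2}+\eps_1,\qquad\|w^1\|_\sW+\|R^1\|_\sS\le\eps_1.
\]
Repeat the procedure with tolerances $\eps_k\le1$ such that $(C_d+1)\sum_k\eps_k^{1/2}\le\delta$. In regime ($a$), use the exponent $q+k$ at the $k$-th repetition. Then $w:=\sum_kw^k$ converges in $\sE$ and satisfies the stated bounds. Since $R^k\to0$ in $L^1_{t,x}$, the field $V+w$ is a weak solution.
\end{proof}

Before proving Theorem \ref{thm:sharp}, we check that Theorem \ref{thm:main} lies outside the $BV$ theory even for constant density.

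\begin{prop}\label{prop:notBV}
For $d\ge2$, $\nu>0$ and $\theta=1$, there is an unforced weak solution of \eqref{eq:NS} with $\rho\equiv1$ that does not belong to $L^1_tBV_x$.
\end{prop}

\begin{proof}
Ornstein's theorem \cite{Or62} states that, among linearly independent homogeneous constant-coefficient operators of the same order, none is bounded in $L^1$ by the others on test functions. Apply it to $\Delta$, $\partial_1\partial_2$ and $\partial_1^2-\partial_2^2$ in the plane. We obtain smooth periodic fields $U_n=\nabla^\perp\psi_n(x_1,x_2)$ with
\[
\|\nabla U_n\|_{L^1}=1,\qquad\|\nabla U_n+\nabla U_n^T\|_{L^1}\le4^{-n}.
\]
For $\lambda_n\in\N$, set
\[
V_n:=\zeta_n(t)\lambda_n^{-1}U_n(\lambda_nx),\qquad R_n:=\nu(\nabla V_n+\nabla V_n^T)-V_n\otimes V_n-\RR\partial_tV_n.
\]
Then $(V_n,R_n)$ is a pair in $I_n$. For $\lambda_n$ large, $\|V_n\|_{L^2_{t,x}}\le2^{-n}$ and $\|R_n\|_{L^1_{t,x}}\le2\nu4^{-n}$.

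Let $V_n+w_n$ be given by Proposition \ref{prop:realize} in regime ($a$), with $\delta=2^{-n}$. These solutions have disjoint time supports and summable $L^2_{t,x}$ norms, so their sum $u$ is a weak solution. But $\int_{I_n}\|\nabla u\|_{L^1}\,dt\ge1-2^{-n}$ for every $n$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}}
Let $R_n:=-\RR(\partial_tv_n+\Lambda v_n)$. Then $(v_n,R_n)$ is a pair in $I_n$. Since $\theta<1$, we have $s<1$. Fixing $\alpha\in(s,1)$, we get from \eqref{eq:vn}
\[
\|R_n\|_{C_tL^2_x}\le C\|v_n\|_{C^1_tC^\alpha_x}\le Cn^62^{-(1-\alpha)n}.
\]
Apply Proposition \ref{prop:realize} with $\delta=\delta_n$, in the regime that corresponds to the statement. In regime ($a$) take $q=n+1$. We obtain weak solutions $v_n+w_n$ on $\R\times\T^d$ with disjoint time supports and summable $\sE$ norms. Therefore
\[
u:=\sum_n(v_n+w_n)=v+w
\]
is a weak solution in $\sE$, and it satisfies the hypothesis of Lemma \ref{lem:noflow}.

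A regular Lagrangian flow would induce a regular plan of mass $1$ that is deterministic at time $0$. By Lemma \ref{lem:noflow} there is none. This proves ($b$).

In regime ($a$) we have $w\in L^1_tW^{1,q}_x$ for every $q<\infty$, and so $u\in L^1_tC^\alpha_x$ for every $\alpha<1$. Moreover, $u\in L^1((\eps,1),W^{1,4d})$ for every $\eps>0$. Fix $\tau\in(0,1]$, and let $\eta$ be a plan for $u$ on $[0,\tau]$ with marginals $\Leb$.

We first show that almost every point at time $\tau$ lies on exactly one integral curve, arguing as Caravenna and Crippa \cite{CC21}. Let $\mathsf M$ be the spatial maximal operator. By Morrey's inequality, for almost every $t$ and all $x,y$,
\[
|u(t,x)-u(t,y)|\le U(t,x)\dist(x,y),\qquad U:=C\big(\mathsf M|\nabla u|^{2d}\big)^{1/(2d)}.
\]
The maximal inequality gives $U\in L^1((\eps,1)\times\T^d)$ for every $\eps>0$. Hence $\eta$-almost every $\gamma$ satisfies $\int_\eps^\tau U(t,\gamma(t))\,dt<\infty$ for all $\eps>0$. By Gronwall's inequality, any integral curve that meets such a $\gamma$ at time $\tau$ agrees with it on $(0,\tau]$, and then on $[0,\tau]$ by continuity.

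Thus, for almost every $y$, there is exactly one integral curve $\gamma_y$ on $[0,\tau]$ with $\gamma_y(\tau)=y$, and $\eta$ is the image of $\Leb$ under $y\mapsto\gamma_y$.

Now let $X$ be a selection of characteristics, and suppose that $(X_\tau)_\sharp\Leb$ is not singular. Choose a Borel set $D$ of positive $(X_\tau)_\sharp\Leb$-measure, on which the singular part of this measure vanishes and the density of its absolutely continuous part is bounded by a constant $K$. Let $\eta'$ be the image under $x\mapsto X(\cdot,x)|_{[0,\tau]}$ of the restriction of $\Leb$ to $X_\tau^{-1}(D)$.

Then $\eta'\ne0$ and $(e_\tau)_\sharp\eta'\le K\Leb$. It follows that $\eta'$ is the image of $(e_\tau)_\sharp\eta'$ under $y\mapsto\gamma_y$, and hence $\eta'\le K\eta$. So $\eta'$ is a nonzero regular plan, deterministic at time $0$. This contradicts Lemma \ref{lem:noflow} and proves ($a$). \qed

\begin{rmk}
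The last argument also applies with $w=0$. The divergence-free field $v$ belongs to $C^k_tC^\alpha_x$ for all $k\in\N$ and $\alpha<1$, and $(X_t)_\sharp\Leb$ is singular for each of its selections and each $t>0$. Thus absolutely continuous selections need not exist in the class considered in \cite{Pa23}.
\end{rmk}

\end{document}
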